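\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\lmax}{\lambda_{\max}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Singular points of no-sign obstacle problems]{Uniqueness of blowups at singular points of fully nonlinear no-sign obstacle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that blowups are unique at the singular points of $F(D^2u)=\chi_{B_1\setminus\{u=|Du|=0\}}$ if the uniformly elliptic operator $F$ is either convex or $C^1$, and that uniqueness can fail if it is neither. For convex $F$ we obtain an explicit rate of convergence. For the Laplacian we obtain the optimal rate $r^{1/2}$ on the top stratum, which proves a conjecture of Jeon and Shahgholian in a stronger form.
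\end{abstract}

\maketitle

\section{Introduction}

We study the singular points of the fully nonlinear no-sign obstacle problem
\begin{equation}\label{P}
F(D^2u)=\chi_\Omega\quad\text{a.e. in }B_1,\qquad \Omega=B_1\setminus\Lambda,\quad \Lambda=\{u=|Du|=0\}.
\end{equation}
Here $n\ge2$, the function $u\in C^1(B_1)\cap W^{2,n}_{loc}(B_1)$ is bounded, and $F(0)=0$. The operator $F$ is uniformly elliptic, that is,
$$\M^-(M-M')\le F(M)-F(M')\le \M^+(M-M'),$$
where $\M^\pm$ are Pucci's operators. Write $\|\cdot\|_r$ for the supremum norm on $B_r$, and set
$$u_{x^0,r}(x)=\frac{u(x^0+rx)}{r^2},\qquad u_r=u_{0,r},$$
$$\Q=\{q\text{ homogeneous quadratic polynomial}:\ F(D^2q)=1\}.$$
A point $x^0\in\partial\Omega\cap B_1$ belongs to the singular set $\Sigma$ if $u_{x^0,r_j}$ converges locally uniformly to some $q\in\Q$ along \emph{one} sequence $r_j\to0$. We call $q$ a blowup at $x^0$. Both $u$ and $q$ may change sign.

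For the Laplacian, Chen, Feng and Li \cite{CFL} proved that $q$ does not depend on the sequence, answering a question in \cite{PSU}. Their argument relies on Monneau's formula, so it is tied to the Laplacian, and it gives no rate. Our main result is the following.

\begin{theorem}\label{main}
Let $u$ solve \eqref{P}, let $0\in\Sigma$, and let $q_0\in\Q$ be a blowup at $0$. Assume that $F$ is convex, or that $F$ is $C^1$ in a neighborhood of $D^2q_0$. Then $u_r\to q_0$ in $C^1_{loc}(\R^n)$ as $r\to0$.
\end{theorem}

For convex $F$ the solution is $C^{1,1}$ by \cite{FSh}, so the convergence holds in $C^{1,\alpha}_{loc}$ for all $\alpha<1$. In this case we also get a uniform rate, with no differentiability of $F$. Universal constants are those determined by $n$, the ellipticity constants and $\|u\|_1$. With a small universal $c>0$, put
$$\omega_1(r)=r^c,\qquad \omega_2(r)=e^{-c\sqrt{|\log r|}},\qquad \omega_p(r)=|\log r|^{-\frac2{p-2}}\quad(p\ge3).$$

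\begin{theorem}\label{rate}
Let $F$ be convex and let $u$ solve \eqref{P}. At each $x^0\in\Sigma\cap B_{1/2}$ the blowup $q_{x^0}$ is unique, and for a universal $C$,
$$\|u_{x^0,r}-q_{x^0}\|_1\le C\omega_p(r)\quad\text{for }0<r<\tfrac14,\qquad p=\min\{\operatorname{rank}D^2q_{x^0},\,n-1\}.$$
For $1\le p\le n-1$, the stratum $\Sigma_{n-p}=\{x^0\in\Sigma:\operatorname{rank}D^2q_{x^0}=p\}$ is locally contained in an $(n-p)$-dimensional manifold of class $C^{1,\omega_p}$.
\end{theorem}

For the equation considered in \cite{CFL} we find the exact exponent on the top stratum.

\begin{theorem}\label{half}
Let $u$ solve \eqref{P} with $F(D^2u)=\Delta u$. Then for a universal $C$,
$$\|u_{x^0,r}-q_{x^0}\|_1\le Cr^{1/2}\quad\text{for all }x^0\in\Sigma_{n-1}\cap B_{1/2}\text{ and }0<r<\tfrac14,$$
and $\Sigma_{n-1}$ is locally contained in a $C^{1,1/2}$ hypersurface. The rate $r^{1/2}$ is optimal in every dimension.
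\end{theorem}

The assumption on $F$ in Theorem \ref{main} cannot be dropped.

\begin{theorem}\label{counter}
For $n\ge24$ there are a uniformly elliptic $F$ and a convex solution $u\in C^{1,1}(B_1)$ of \eqref{P} such that $0\in\Sigma$, but $u_r$ has no limit as $r\to0$.
\end{theorem}

In the proofs of Theorems \ref{main} and \ref{rate}, the next lemma takes the place of monotonicity formulas for $u$. By a \emph{Jacobi field} of $u$ we mean a function
$$\phi=a\,(x\cdot Du-2u)+\xi\cdot Du,\qquad a\in\R,\ \xi\in\R^n.$$

\begin{lemma}\label{key}
Let $u$ solve \eqref{P}, with $0\in\Sigma$ and $|Du|\le N\rho$ in $B_\rho$. There is $\eta>0$, depending only on $n$, $N$ and the ellipticity constants, such that no Jacobi field satisfies $\phi\ge|Du|-\eta\rho$ in $B_\rho$.
\end{lemma}

\begin{remark}
For $u\ge0$ and the Laplacian, uniqueness is due to Caffarelli \cite{C98} (see also \cite{Mo}), and rates were found in \cite{CSV,FSe}. Savin and Yu \cite{SY1,SY2} treated $u\ge0$ for operators that are both convex and continuously differentiable. In \cite{SY1} they obtain $C^{1,\alpha}$ and $C^{1,\log^\eps}$ covering manifolds, and point out that differentiability is essential to their method. Theorem \ref{main} needs no sign condition and only one of the two properties of $F$.

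Without a sign condition there is no comparison principle between solutions. In that setting the singular set was studied for the Laplacian in \cite{CS,CFL,JS}. On the lower strata, Jeon and Shahgholian \cite{JS} obtain the modulus $|\log r|^{-1/(2(n-1))}$ at points with nonnegative blowup, under an extra smallness assumption on $\{u<0\}$. On the top stratum they conjecture a $C^{1,\alpha}$ covering, and that the points of frequency below $5/2$ form a set of dimension at most $n-3$ \cite[Conjecture 1]{JS}. By Theorem \ref{half} there are no such points, so all parts of the conjecture hold.
\end{remark}

\begin{remark}
Several ideas below come from earlier work. Lemma \ref{key} is a form of Caffarelli's directional monotonicity argument \cite{C98}, with $|Du|^2$ in place of $u$ as in \cite{FSh}. Lemma \ref{semiconvex} is a no-sign version of his convexity estimate \cite{C77}. From \cite{SY1} we take the comparison with unconstrained solutions, its use to improve convexity, and the exclusion of low frequencies by monotonicity. The quantity used in Section \ref{s4} is a discrete version of Monneau's functional, with a free choice of the reference polynomial as in \cite{CFL}. Theorem \ref{counter} is built on a function of Nadirashvili and Vl\u adu\c t \cite{NV}.

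We do not settle the case of concave $F$ that is not $C^1$, or of general $F$ in dimensions below $24$. We do not address the optimality of $\omega_p$ for $p\ge2$.
\end{remark}

\section{Proof of Lemma \ref{key} and preliminary lemmas}

We use the theory of viscosity solutions in \cite{CC,CIL} freely. We call $\psi$ a Pucci subsolution if $\M^+(D^2\psi)\ge0$, and a Pucci supersolution if $\M^-(D^2\psi)\le0$. A quadratic polynomial $P$, not necessarily homogeneous, is \emph{admissible} if $F(D^2P)=1$.

Since $D^2u=0$ a.e. on $\Lambda$, the Bony--Lions maximum principle \cite{Li} shows that $F(D^2u)\le1$ in the viscosity sense. It also shows that if $\varphi\in C^2$ and $u-\varphi$ has a local maximum at $x$, then
\begin{equation}\label{touch}
F(D^2\varphi(x))\ge1,\qquad\text{or else}\qquad x\in\Lambda\ \text{ and }\ D^2\varphi(x)\ge0.
\end{equation}
In particular $0\le F(D^2u)\le1$ in the viscosity sense, so interior $C^{1,\alpha}$ estimates hold. For admissible $P$ they give
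\begin{equation}\label{grad}
|D(u-P)(x)|\le C\Big(\ell^{-1}\osc_{B_\ell(x)}(u-P)+\ell\Big),
\end{equation}
where the last term can be omitted if $B_\ell(x)\subset\Omega$. We will often use the local maximum principle \cite[Theorem 4.8]{CC}: a continuous Pucci subsolution $\psi\ge0$ satisfies
\begin{equation}\label{lmp}
\|\psi\|_\rho\le C_{\rho,\rho'}\|\psi\|_{L^{1/2}(B_{\rho'})}\qquad(\rho<\rho').
\end{equation}

Let $\phi$ be a Jacobi field. On compact subsets of $\Omega$ and for small $t$, the function
$$u^t(x)=(1+ta)^{-2}u\big((1+ta)x+t\xi\big)=u+t\phi+o(t)$$
solves $F(D^2u^t)=1$. Hence $\phi$ is both a Pucci subsolution and a Pucci supersolution in $\Omega$. Since $\phi=0$ on $\Lambda$, \emph{the functions $\phi_+$ and $\phi_-$ are Pucci subsolutions in $B_1$.}

\begin{proof}[Proof of Lemma \ref{key}]
By scaling let $\rho=1$. We first show that every Jacobi field satisfies
\begin{equation}\label{bern}
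\M^-\big(D^2(\phi-\tfrac12|Du|^2)\big)\le-c_0<0\quad\text{in }\Omega.
\end{equation}
Locally in $\Omega$, consider the sup-convolution
$$\hat u^t(x)=\sup_y\Big\{u(y)-\frac{|x-y|^2}{2t}\Big\}=u+\frac t2|Du|^2+o(t).$$
Let a quadratic polynomial with Hessian $Y$ touch $\hat u^t$ from above. After increasing $Y$ slightly we have $I+tY>0$. Its inf-convolution has Hessian $X=Y(I+tY)^{-1}$ and touches $u$ from above at a point of $\Omega$. So $F(X)\ge1$, and $X$ has an eigenvalue at least $c>0$. Then $Y-X=tXY\ge0$ has an eigenvalue at least $c^2t$, and $F(Y)\ge1+c_0t$. Thus $\M^-(D^2(u^t-\hat u^t))\le-c_0t$. Dividing by $t$ and letting $t\to0$ gives \eqref{bern}.

Now suppose $\phi\ge|Du|-\eta$ in $B_1$, and let $|\zeta|\le\frac12$. The function
$$\psi=N(\phi-\zeta\cdot Du)-\tfrac12|Du|^2$$
satisfies $\psi\ge-N\eta$ in $B_1$, $\psi=0$ on $\Lambda$, and $\M^-(D^2\psi)\le-c_0$ in $\Omega$. Suppose $\psi(x^0)<0$ with $x^0\in B_{1/2}$. For a small fixed $c_1$, the negative minimum of $\psi+c_1|x-x^0|^2$ over $\overline B_{3/4}$ is then attained on $\partial B_{3/4}$. This is impossible if $N\eta<c_1/16$. Hence $\phi\ge\frac12|Du|$ in $B_{1/2}$.

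Passing to a blowup $q\in\Q$ we get $\xi\cdot Dq\ge\frac12|Dq|$ in $\R^n$. The left side is odd, so $q=0$, a contradiction.
\end{proof}

For a sequence $w_k$, we denote by $w^*$ and $w_*$ its upper and lower half-relaxed limits. Limits of closed sets are in the sense of Kuratowski.

\begin{lemma}\label{compact}
Let $u_k$ solve \eqref{P} for operators $F_k$ with the same ellipticity constants, and let $P_k$ be admissible for $F_k$ with $D^2P_k\to A$. Suppose $\eps_k\to0$ and $w_k=(u_k-P_k)/\eps_k$ is bounded. Along a subsequence,
$$G_k(M)=\eps_k^{-1}\big(F_k(D^2P_k+\eps_kM)-1\big)$$
converges locally uniformly to some $G$, and $\Lambda(u_k)$ converges to a set $Z$ contained in a hyperplane. Moreover $w_k$ converges in $C^1_{loc}(B_1\setminus Z)$ to a solution of $G(D^2w)=0$, and $G(D^2w_*)\le0$ in $B_1$.

If also $G(D^2w^*)\ge0$ in $B_1$, then $w_k$ converges locally uniformly in $B_1$ to a solution of $G(D^2w)=0$.
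\end{lemma}

\begin{proof}
By \eqref{grad}, $D(u_k-P_k)\to0$ locally uniformly. So $A(z-z')=0$ for $z,z'\in Z$. As $A\neq0$, we may assume $Z\subset\{x_n=a\}$. The rest of the first part follows from interior estimates and stability.

Under the last assumption, $\psi=w^*-w_*\ge0$ is a bounded upper semicontinuous Pucci subsolution that vanishes off $\{x_n=a\}$. Suppose $\psi(x^0)>0$. For large $L$, the function $\psi-L|x-x^0|^2$ has an interior maximum at a point of the hyperplane where $\psi>0$. This point is also a local maximum of $\psi-L|x-x^0|^2+L'(x_n-a)^2$ for every $L'$, which is impossible for large $L'$. So $w^*=w_*$.
\end{proof}

The next lemma deals with polynomials that are not convex.

\begin{lemma}\label{saddle}
Let $\mathcal A$ be a compact set of symmetric matrices, and let $F$ be convex, or $C^1$ near $\mathcal A$. There are $c,C,\alpha>0$ with the following property. Let $P$ be admissible with $D^2P\in\mathcal A$ and $\lmin(D^2P)=-\mu<0$, and suppose $\|u-P\|_1\le\eps\le c\mu$. Then for each $x^0\in B_{1/2}$ there is an admissible $P_{x^0}$ with
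$$|u-P_{x^0}|\le C\eps|x-x^0|^{2+\alpha},$$
and $|\Lambda\cap B_{1/2}|=0$. For convex $F$ the constants depend only on $n$, $\mathcal A$ and the ellipticity constants.
\end{lemma}

\begin{proof}
Replace $\mathcal A$ by a slightly larger compact neighborhood. We claim that there are $\rho<\frac12$ and $C$ such that, if $c$ is small, some admissible $P'$ satisfies
$$|D^2P'-D^2P|\le C\eps,\qquad \|u-P'\|_\rho\le\tfrac12\eps\rho^2.$$
Otherwise apply Lemma \ref{compact} to counterexamples with $\eps_k/\mu_k\to0$. For any fixed test function $\varphi$, the Hessian of $P_k+\eps_k\varphi$ has a negative eigenvalue when $k$ is large. So $G(D^2w^*)\ge0$ by \eqref{touch}, and $w_k\to w$ locally uniformly. The operator $G$ is convex or linear, so $w$ has a $C^{2,\alpha}$ estimate. Let $T$ be its second order Taylor polynomial at $0$. Then $P_k+\eps_kT+o(\eps_k)|x|^2$ is admissible for a suitable choice of the last term. It satisfies the claim if $\rho$ is small, a contradiction.

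Iterate the claim starting from $B_{1/2}(x^0)$. The Hessians move by at most $C\eps\le Cc\mu$ in total, so after decreasing $c$ the hypotheses hold at every step. This gives $P_{x^0}$. At a density point $x^0$ of $\Lambda$ we would have $P_{x^0}=0$, which is not admissible.
\end{proof}

If $F(D^2h)=1$ in $B_1$ and $P$ is admissible, then for some $\alpha\in(0,1)$,
\begin{equation}\label{EK}
\|h-P\|_{C^{2,\alpha}(B_{2/3})}\le C\|h-P\|_1.
\end{equation}
For convex $F$ this is the Evans--Krylov theorem. For $F$ of class $C^1$ near $\mathcal A$, it holds when $D^2P\in\mathcal A$ and $\|h-P\|_1$ is small. This is Savin's theorem \cite{Sa,ASS}; the preceding iteration also proves it, since $w^*$ is then automatically a subsolution.

Given $r_0$ and a small $\theta$, let $r_i=\theta^ir_0$, and let $h_i$ solve
$$F(D^2h_i)=1\ \text{ in }B_{r_i},\qquad h_i=u\ \text{ on }\partial B_{r_i}.$$
Then $h_i\le u$ in $B_{r_i}$ and $h_i\le h_{i+1}$ in $B_{r_{i+1}}$. Let $P_i$ be the second order Taylor polynomial of $h_i$ at $0$, and set
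\begin{equation}\label{defs}
A_i=D^2P_i,\qquad d_i=r_i^{-2}(h_{i+1}-h_i)(0)\ge0,\qquad e_i=r_i^{-2}\|h_i-P_i\|_{r_i/2}.
\end{equation}
In the $C^1$ case we use these objects only when $u_{r_i}$ is so close to $q_0$ that \eqref{EK} applies. By the maximum principle,
\begin{equation}\label{below}
u-P_i\ge-e_ir_i^2\ \text{ in }B_{r_i/2},\qquad \min_{\partial B_{r_{i+1}}}(u-P_i)\le d_ir_i^2.
\end{equation}
The maximum principle and \eqref{EK} also give, for $q\in\Q$ (with $q=q_0$ in the $C^1$ case),
\begin{equation}\label{basic}
0\le u-h_i\le2\|u-q\|_{r_i},\qquad d_i+e_i+r_i^{-2}\|P_i-q\|_{r_i}\le C\|u_{r_i}-q\|_1.
\end{equation}

\begin{lemma}\label{replace}
There is $\theta_0>0$ such that for $\theta\le\theta_0$,
$$e_{i+1}+|A_{i+1}-A_i|\le\tfrac12e_i+C_\theta d_i.$$
\end{lemma}

\begin{proof}
By \eqref{EK}, $|h_i-P_i|\le C\theta^\alpha e_ir_{i+1}^2$ in $B_{r_{i+1}}$. By Harnack's inequality, $0\le h_{i+1}-h_i\le Cd_ir_i^2$ in $B_{3r_{i+1}/4}$. Applying \eqref{EK} to $h_{i+1}-P_i$ in the latter ball, we bound the left side by $C\theta^\alpha e_i+C\theta^{-2}d_i$.
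\end{proof}

\section{Proof of Theorem \ref{rate}}

By Lemma \ref{replace}, uniqueness will follow from $\sum d_i<\infty$. We will see that the lower bound for $D^2u$ improves by a multiple of $d_i$ at each step. The main point is that this lower bound controls the distance from $u$ to $\Q$. Since $F$ is not differentiable, we cannot prove this by linearizing the equation.

In this section $F$ is convex. By the $C^{1,1}$ estimate of \cite{FSh}, after a translation and a rescaling we may assume that $x^0=0$ and $|D^2u|\le N$ in $B_1$, with $N$ universal. In compactness arguments $F$ may vary, with $N$ and the ellipticity constants fixed.

Let $\Lambda^*\subset\Lambda$ be the set of points all of whose neighborhoods meet $\Lambda$ in positive measure. Off $\Lambda^*$ we have $F(D^2u)=1$ and $u\in C^{2,\alpha}_{loc}$. Let $|\xi|=1$, $\kappa\ge0$ and $F(D^2h)=1$. By convexity,
$$\tilde u=\frac{u(\cdot+t\xi)+u(\cdot-t\xi)+\kappa t^2h}{2+\kappa t^2}$$
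satisfies $F(D^2\tilde u)\le1$. Letting $t\to0$ in $(\tilde u-u)/t^2$ we find that
\begin{equation}\label{super}
\partial_{\xi\xi}u-\kappa(u-h)\quad\text{is a Pucci supersolution off }\Lambda^*.
\end{equation}

\begin{lemma}\label{semiconvex}
There is a universal modulus of continuity $\sigma$ such that $D^2u(x)\ge-\sigma(\dist(x,\Lambda^*))I$ for $x\in B_{1/2}\setminus\Lambda^*$.
\end{lemma}

\begin{proof}
Consider all sequences of solutions $u_k$ in balls $B_{R_k}$ with $|D^2u_k|\le N$ and $0<\dist(0,\Lambda^*(u_k))=o(R_k)$. Let $\mu$ be the supremum of $\limsup\big(-\lmin(D^2u_k(0))\big)$ over these sequences. We must show $\mu\le0$.

Suppose $\mu>0$. By a diagonal argument some sequence attains $\mu$. Rescale it so that $\dist(0,\Lambda^*(u_k))=1$. Along a subsequence $u_k\to U$ in $C^1_{loc}(\R^n)$, $F_k\to F$ and $\Lambda^*(u_k)\to Z$. We have $DU=0$ on $Z$. Off $Z$ the convergence is in $C^2_{loc}$, $F(D^2U)=1$, and $D^2U\ge-\mu I$ by the definition of $\mu$. We may assume $\partial_{11}U(0)=-\mu$.

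By the strong minimum principle, $\partial_{11}U=-\mu$ in the component $O$ of $\R^n\setminus Z$ containing $0$. The first column of the nonnegative matrix $D^2U+\mu I$ then vanishes in $O$, so $\partial_1U=-\mu(x_1-a)$ in $O$ for some $a$. Hence $\partial O\subset\{x_1=a\}$, and $O$ contains an open half-space bounded by this hyperplane. There
$$U=-\tfrac\mu2(x_1-a)^2+V(x_2,\dots,x_n).$$
The right side is an entire solution with bounded Hessian, so by \eqref{EK} it is an admissible polynomial $P$. Its Hessian has eigenvalues of both signs. So $Z\cap\{x_1=a\}\subset\{DP=0\}$ has codimension at least two, and $O$ contains the other half-space too. Thus $U=P$ in $\R^n$. Lemma \ref{saddle}, applied in $B_4$ to $P+o(1)|x|^2$, gives $\Lambda^*(u_k)\cap B_2=\emptyset$ for large $k$, a contradiction.
\end{proof}

Define
$$\eps(r)=\min_{q\in\Q}\|u_r-q\|_1,\qquad E(r)=\sup_{s\le r}\eps(s),$$
and let $m(r)$ be the least $m\ge0$ such that $D^2u\ge-mI$ a.e. in $B_r$.

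\begin{lemma}\label{flat}
$E(r)$ is bounded by a universal modulus of continuity.
\end{lemma}

\begin{proof}
Let $u_k$ be solutions with $0\in\Sigma(u_k)$, let $\rho_k\to0$, and let $U$ be a limit of $(u_k)_{\rho_k}$. It suffices to show that $F(D^2U)=1$ in $\R^n$ for the limit operator, since then $U\in\Q$.

This is clear if $\dist(0,\Lambda^*(u_k))/\rho_k\to\infty$. Otherwise $U$ is convex by Lemma \ref{semiconvex}. So $U\ge0$, and $F(D^2U)=1$ in $\{U>0\}$. We are done if the convex set $\{U=0\}$ has measure zero. If not, it contains $0$ and a ball $B_\delta(z)$. A blowup $V$ of $U$ at $0$ is convex and vanishes on the cone over $B_\delta(z)$, so it is nonincreasing in every direction of this cone. That is, $-z\cdot DV\ge\delta|DV|$. Since $V$ is a $C^1_{loc}$ limit of rescalings of the $u_k$, this contradicts Lemma \ref{key}.
\end{proof}

\begin{lemma}\label{decay}
There are universal $\eps_1,\theta_1,C_1>0$ such that $E(r)\le\eps_1$ implies
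$$E(\theta_1r)\le\tfrac12E(r)+C_1m(r).$$
\end{lemma}

\begin{proof}
As $E$ and $m$ are monotone, it is enough to bound $\eps(\theta_1r)$, and we may take $r=1$. If this fails, there are solutions $u_k$ with $\eps_k:=E_k(1)\to0$ and $m_k(1)=o(\eps_k)$, for which $\eps(\theta_1)>\eps_k/2$. Let $q_k$ be optimal at scale $1$, and apply Lemma \ref{compact} to $w_k=(u_k-q_k)/\eps_k$, with $D^2q_k\to A$. Then $Du_k\to Ax$ locally uniformly, so $Z\subset\ker A$. The optimal polynomials at consecutive dyadic scales differ by at most $C\eps_k$. Hence
\begin{equation}\label{vanish}
|w_k(x)|\le C|x|^2(1+|\log|x||)\le C|x|^{3/2}.
\end{equation}

We claim that $G(D^2w^*)\ge0$. Suppose that $w^*-\varphi$ has a strict local maximum, where $\varphi$ is quadratic and $G(D^2\varphi)<0$. For small $\tau>0$, the function $w^*-\varphi+\tau|Ax|$ has a local maximum at a nearby point $z$. Off $\ker A$ the function $w^*$ is a solution and $|Ax|$ is smooth and convex. Therefore $Az=0$, and for small $x$,
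\begin{equation}\label{kink}
w^*(z+x)-w^*(z)-D\varphi(z)\cdot x\le C|x|^2-\tau|Ax|.
\end{equation}
Also $w^*-\varphi-|x-z|^4$ has a strict local maximum at $z$. So along a subsequence $w_k-\varphi-|x-z|^4$ has local maxima $z_k\to z$, with $w_k(z_k)\to w^*(z)$ and $Dw_k(z_k)\to D\varphi(z)$. By \eqref{touch}, $z_k\in\Lambda(u_k)$. Using $u_k(z_k)=|Du_k(z_k)|=0$ and \eqref{kink}, we get, uniformly for small $x$,
\begin{align*}
u_k(z_k+x)&=q_k(x)+\eps_k\big(w_k(z_k+x)-w_k(z_k)-Dw_k(z_k)\cdot x\big)\\
&\le q_k(x)+\eps_k\big(C|x|^2-\tau|Ax|+o(1)\big).
\end{align*}
On the other hand, $m_k(1)=o(\eps_k)$ gives
$$u_k(z_k+x)\ge u_k(x)+z_k\cdot Du_k(x)-o(\eps_k).$$
Together with \eqref{vanish}, these inequalities yield
$$-\frac{z_k\cdot Du_k(x)}{\tau\eps_k}\ge|Du_k(x)|-\frac C\tau|x|^{3/2}-o(1).$$
This contradicts Lemma \ref{key} in a small ball $B_\rho$, and the claim follows.

By Lemma \ref{compact}, $w_k\to w$ locally uniformly, where $G(D^2w)=0$, $|w|\le1$ and $G$ is convex. By \eqref{vanish}, the second order Taylor polynomial $T$ of $w$ at $0$ is homogeneous of degree two. Comparing $u_k$ with $q_k+\eps_kT+o(\eps_k)|x|^2\in\Q$ gives $\eps(\theta_1)\le(C\theta_1^\alpha+o(1))\eps_k$. This is a contradiction if $C\theta_1^\alpha\le\frac14$.
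\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Fix $\theta=\min\{\theta_0,\theta_1,\frac1{20}\}$ and a small universal $r_0$, and use the notation \eqref{defs}.

\emph{Step 1: uniqueness.} Let $b_i=\max\{m(r_i),E(r_i)/(4C_1)\}$. By Lemma \ref{decay} and \eqref{basic},
\begin{equation}\label{bi}
\frac{E(r_{i+1})}{4C_1}\le\frac34b_i,\qquad d_i+e_i\le Cb_i,\qquad 0\le u-h_i\le8C_1b_ir_i^2.
\end{equation}
For $|\xi|=1$, consider in $B_{r_i}\setminus\Lambda^*$ the function
$$\partial_{\xi\xi}u+b_i-\frac{u-h_i}{8C_1r_i^2}.$$
Its lower limits at $\partial B_{r_i}$ are nonnegative because $u=h_i$ there. Its lower limits at $\Lambda^*$ are nonnegative by Lemma \ref{semiconvex} and \eqref{bi}. By \eqref{super} it is nonnegative.

By Harnack's inequality, $u-h_i\ge h_{i+1}-h_i\ge cd_ir_i^2$ in $B_{r_{i+1}/2}$. The weak Harnack inequality for the supersolution $u-h_i$ extends this bound to $B_{r_{i+1}}$, with a smaller $c$. Hence $\partial_{\xi\xi}u\ge-b_i+cd_i$ in $B_{r_{i+1}}\setminus\Lambda^*$. With \eqref{bi} we get $b_{i+1}\le b_i-cd_i$.

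Put $\beta_i=b_i+\kappa e_i$ with $\kappa>0$ small and universal. Then $b_i\le\beta_i\le2b_i$, and Lemma \ref{replace} gives
\begin{equation}\label{lyap}
\beta_{i+1}\le\beta_i-c(d_i+e_i),\qquad \sum_{l\ge i}|A_{l+1}-A_l|\le Cb_i.
\end{equation}
So $A_i$ converges to a matrix $A$. By \eqref{basic} and Lemma \ref{flat}, $u_r\to q_0=\frac12x\cdot Ax$, and
\begin{equation}\label{dist}
\|u_{r_i}-q_0\|_1\le Cb_i.
\end{equation}

\emph{Step 2: a lower bound for $d_i+e_i$.} Let $p=\min\{\operatorname{rank}A,n-1\}$. Define $\Theta(b)$ to be $b$ if $p=1$, $b/|\log b|$ if $p=2$, and $b^{p/2}$ if $p\ge3$. We claim that
\begin{equation}\label{cap}
\Lambda^*\cap B_{r_{i+1}}\ne\emptyset\ \text{ and }\ b_{i+1}>\tfrac34b_i\qquad\Longrightarrow\qquad d_i+e_i\ge c\,\Theta(b_i).
\end{equation}
By Lemmas \ref{semiconvex} and \ref{flat}, $b=b_i$ is here as small as we wish if $r_0$ is small. Rescale so that $r_i=1$, and put $T=\|u-P_i\|_{1/8}\le Cb$. Let the $x_n$-axis be an eigendirection for the largest eigenvalue of $A$. By \eqref{dist} and \eqref{grad}, $|D(u-q_0)|\le C\sqrt b$ in $B_{1/2}$. So $\Lambda\cap B_{1/2}\subset\{|x_n|\le C\sqrt b\}$, and using \eqref{grad} again,
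\begin{equation}\label{grad2}
|D(u-q_0)|\le C\min\{\sqrt b,\ b/|x_n|\}\quad\text{in }B_{1/3}.
\end{equation}

Fix a small universal $\gamma$, and let $b\ll\gamma^2$. By \eqref{EK}, $|D^2u-A_i|\le C_\gamma T$ in $B_{1/10}\cap\{|x_n|\ge\gamma\}$. Let $a=(C_\gamma T-\lmin(A_i))_+$. For $|\xi|=1$, extend $(-\partial_{\xi\xi}u-a)_+$ by zero on $\Lambda^*$. By Lemma \ref{semiconvex} and \eqref{super} this is a continuous Pucci subsolution. It is at most $b$, and in $B_{1/10}$ it vanishes for $|x_n|\ge\gamma$. So \eqref{lmp} gives $m(\theta)\le a+b/2$. But $m(\theta)>\frac34b$ by \eqref{bi} and our assumption. Hence
$$C_\gamma T-\lmin(A_i)\ge b/4.$$
Since $\Lambda^*$ meets $B_\theta$, Lemma \ref{saddle} in $B_{1/8}$ gives $\lmin(A_i)\ge-CT$. It follows that $T\ge cb$ and $|\lmin(A_i)|\le Cb$. Hence $|\lmin(A)|\le Cb$.

Thus there is a subspace $V$ of codimension $p$ on which $|A\xi|\le Cb|\xi|$: take $\ker A$ if it is nontrivial, and an eigenline for $\lmin(A)$ otherwise. For unit $\xi\in V$, \eqref{grad2} gives $|\xi\cdot Du|\le Cb/|x_n|$ in $B_{1/3}$. As $\xi\cdot Du$ is a Jacobi field, \eqref{lmp} improves this to $|\xi\cdot Du|\le Cb$ in $B_{1/4}$.

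Let $g=u-P_i+e_i$, which is nonnegative in $B_{1/2}$. In $B_{1/4}$ we have $|Dg|\le C\sqrt b$, and $|\xi\cdot Dg|\le Cb$ for unit $\xi\in V$. If $e_i\ge T/2$ then \eqref{cap} holds. Otherwise $g\ge T\ge cb$ at some point of $\overline B_{1/8}$. So $g\ge cb/2$ on a cylinder $\mathcal C\subset B_{1/4}$ of radius $c'$ in the directions of $V$ and radius $c'\sqrt b$ in the directions of $V^\perp$. Slicing parallel to $V^\perp$ and using the capacity of a ball in $\R^p$, we get
$$\operatorname{cap}(\mathcal C,B_{1/2})\ge c\,\Theta(b)/b.$$
If $S$ is a subgradient of $F$ at $A_i$, then $\tr(SD^2g)\le F(D^2u)-1\le0$. Compare $g$ with the capacitary potential of $\mathcal C$ for this constant coefficient operator. The Green function of $B_{1/2}$ is bounded below on $B_{1/4}\times B_{1/4}$, so $g\ge c\,\Theta(b)$ in $B_{1/4}$. By \eqref{below}, $\min_{\partial B_\theta}g\le d_i+e_i$. This proves \eqref{cap}.

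\emph{Step 3: the rate.} Let $j\le\infty$ be the first index with $\Lambda^*\cap B_{r_{j+1}}=\emptyset$. If $b_{i+1}\le\frac34b_i$, then $\beta_{i+1}\le\beta_i-b_i/8$ because $\kappa$ is small. With \eqref{lyap} and \eqref{cap} we get $\beta_{i+1}\le\beta_i-c\,\Theta(\beta_i)$ for all $i<j$. So for $i\le j$ either $\beta_i=0$ or
$$\int_{\beta_i}^{\beta_0}\frac{dt}{\Theta(t)}\ge ci.$$
In both cases $\beta_i\le C\omega_p(r_i)$. By \eqref{dist} this proves the estimate for $r\ge r_{j+1}$. If $j<\infty$, then $F(D^2u)=1$ in $B_{r_{j+1}}$. For smaller $r$, \eqref{EK} then gives $\|u_r-q_0\|_1\le C(r/r_j)^\alpha\omega_p(r_j)\le C\omega_p(r)$.

Finally, let $x^0,x^1\in\Sigma_{n-p}$ lie in a compact subset of $B_1$, at a small distance $\rho$ from each other. The polynomials $q_{x^0}(\cdot-x^0)$ and $q_{x^1}(\cdot-x^1)$ differ by at most $C\rho^2\omega_p(\rho)$ on $B_\rho(x^0)$. By Whitney's extension theorem these polynomials are the jets of a function $f\in C^{2,\omega_p}$. On $\Sigma_{n-p}$ we have $Df=0$ and $\operatorname{rank}D^2f=p$. The implicit function theorem gives the manifold.
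\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

The convex case is contained in Theorem \ref{rate}, so let $F$ be $C^1$ near $A=D^2q_0$. If $A$ has a negative eigenvalue, Lemma \ref{saddle} applied to some $u_{r_j}$ gives a second order expansion of $u$ at $0$, and we are done. From now on $A\ge0$ and $K=\ker A$. After a linear change of variables, $DF(A)=I$.

Without convexity \eqref{super} is not available. We will show instead that, as long as $u_r$ stays near $q_0$, their difference is a harmonic polynomial to first order, and that this polynomial cannot drift away from zero.

Say that a sequence \emph{converges off $K$} if it converges in $L^{1/2}_{loc}(\R^n)$ and locally uniformly in $\R^n\setminus K$. Let $\LL$ be the set of harmonic functions on $\R^n\setminus K$ that are limits off $K$ of Jacobi fields $\phi_k$ of $u_{\rho_k}$, for some $\rho_k\to0$ with $u_{\rho_k}\to q_0$. The set $\LL$ is invariant under dilations and multiplication by constants. By a diagonal argument it is closed under convergence off $K$.

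\begin{lemma}\label{fields}
Let $\phi\in\LL$. Then $\phi_+$ and $\phi_-$ are locally bounded and subharmonic in $\R^n$. In particular $\phi\in H^1_{loc}(\R^n)$. There is no $\rho>0$ such that $\phi>0$ in $B_\rho\setminus K$.
\end{lemma}

\begin{proof}
By \eqref{lmp} the $\phi_k$ are locally bounded. The upper half-relaxed limit $\psi$ of $(\phi_k)_+$ is a Pucci subsolution, and equals $\phi_+$ off $K$. Choose coordinates with $K\subset\{x_n=0\}$. Suppose $\psi-\varphi$ has a strict local maximum, with $\Delta\varphi<0$. For small $\tau>0$, the function $\psi-\varphi+\tau|x_n|$ has a nearby local maximum, which must lie on $\{x_n=0\}$. It is then a local maximum of $\psi-\varphi+Lx_n^2$ for every $L$, which is impossible. So $\psi$ is subharmonic. The same applies to $\phi_-$.

Suppose $\phi>0$ in $B_{2\rho}\setminus K$. By \eqref{lmp}, $(\phi_k)_-\to0$ uniformly in $B_\rho$. Choose $L$ so that $L\phi\ge|Ax|$ on $\overline B_\rho\cap\{|Ax|\ge\eta\rho/2\}$. Since $Du_{\rho_k}\to Ax$, we get $L\phi_k\ge|Du_{\rho_k}|-\eta\rho$ in $B_\rho$ for large $k$. This contradicts Lemma \ref{key}.
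\end{proof}

\begin{lemma}\label{linear}
Let $\rho_k,\delta_k\to0$ and $y_k\in K^\perp$, and suppose that
$$w_k=\delta_k^{-1}\big(u_{\rho_k}-q_0(\cdot-y_k)\big)$$
is locally bounded in $\R^n$. Then $|w_k|$ is a Pucci subsolution. A subsequence of $w_k$ converges off $K$ to a function $w$ that is harmonic off $K$, and
\begin{equation}\label{inL}
a(x\cdot Dw-2w)+\xi\cdot Dw+\zeta\cdot Ax\in\LL\qquad(a\in\R,\ \xi\in K,\ \zeta\in\R^n).
\end{equation}

If $K=\{x_n=0\}$, the convergence is locally uniform in $\R^n$. The limit is superharmonic, harmonic off $K\cap\{w=0\}$, and locally $H^2$ up to $K$ from each side. With $D'$ the tangential gradient, the jump $[\partial_nw]$ satisfies
\begin{equation}\label{compl}
[\partial_nw]\,w=0,\qquad [\partial_nw]\,D'w=0\qquad\text{a.e. on }K.
\end{equation}
\end{lemma}

\begin{proof}
Write $\Lambda_k=\Lambda(u_{\rho_k})$. The function $w_k$ is a Pucci supersolution everywhere and a Pucci subsolution off $\Lambda_k$. Also $w_k\le0$ on $\Lambda_k$, because $q_0\ge0$. So $|w_k|$ is a Pucci subsolution.

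Locally $q_0(x-y_k)\le C\delta_k$ on $\Lambda_k$, and $0\in\Lambda_k$. Hence $|y_k|\le C\sqrt{\delta_k}$, and $\Lambda_k$ lies locally within distance $C\sqrt{\delta_k}$ of $K$. As in \eqref{grad2} we get $|Dw_k|\le C/\dist(x,K)$ locally. By Lemma \ref{compact}, in which now $G=\tr$, both $w_k$ and $Dw_k$ converge off $K$ along a subsequence. Then \eqref{inL} holds because
$$a\big((x-y_k)\cdot Dw_k-2w_k\big)+\xi\cdot Dw_k+\zeta\cdot Du_{\rho_k}$$
is a Jacobi field of $u_{\rho_k}$.

Let $K=\{x_n=0\}$. By \eqref{lmp} the Jacobi fields $\partial_jw_k$, $j<n$, are locally bounded. Let $L$ bound $|D'w_k|$ and the oscillation of $w_k$ on a large ball. Fix $z$ and $0<\ell\le1$, and write $t=|x_n-z_n|$. Comparison in the two halves of the cylinder $\{|x'-z'|\le1,\ t\le1\}$ gives
$$w_k(x)\ge w_k(z)-L\ell-\frac L\ell\big(|x'-z'|^2+C(2t-t^2)\big),$$
where $C$ depends only on $n$ and the ellipticity constants. Taking $\ell=|x-z|^{1/2}$, we see that $w_k$ is bounded in $C^{1/2}_{loc}$. So the convergence is locally uniform and $w$ is superharmonic.

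Now \eqref{grad} with $\ell=\delta_k^{2/3}$ gives $|A(x-y_k)|\le C\delta_k^{2/3}$ on $\Lambda_k$, and hence $|w_k|\le C\delta_k^{1/3}$ there. So $w$ is harmonic off $K\cap\{w=0\}$. By Lemma \ref{fields}, $D'w\in H^1_{loc}$, and $\partial_{nn}w=-\sum_{j<n}\partial_{jj}w$ off $K$. This gives the $H^2$ regularity. Finally $D'w=0$ a.e. on $K\cap\{w=0\}$, which proves \eqref{compl}.
\end{proof}

By \eqref{compl}, the terms on $K$ in the Green and Rellich identities vanish. So Almgren's monotonicity formula at the origin, with its case of equality, holds for $w$ and for its even part in $x_n$.

\begin{lemma}\label{liouville}
In Lemma \ref{linear}, assume also that $|w|\le C(1+|x|^2)$. Then $w=b\cdot x+Q$, where $b\in K^\perp$ and $Q$ is a harmonic homogeneous quadratic polynomial.
\end{lemma}

\begin{proof}
If $K$ has codimension at least two, it is removable, and $w=a+b\cdot x+Q$. If $a\ne0$, then $x\cdot Dw-2w$ has a strict sign near $0$. If $\xi\cdot b\ne0$ for some $\xi\in K$, so does $\xi\cdot Dw$. Both are excluded by Lemma \ref{fields}.

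Let $K=\{x_n=0\}$. By reflection the odd part of $w$ is harmonic, so it has the form $x_n(b_n+b'\cdot x')$. It contributes only multiples of $x_n$ to \eqref{inL}, and these can be cancelled by the choice of $\zeta$. So the even part $v$ satisfies
\begin{equation}\label{even}
\partial_jv\in\LL\quad(j<n),\qquad x\cdot Dv-2v\in\LL.
\end{equation}
Assume $v\not\equiv0$. Its frequency is nondecreasing, and at most $2$ by the growth bound. Let $\kappa$ be its limit at $r=0$.

Suppose $\kappa<2$. Normalize the dilations of $v$ in $L^2(\partial B_1)$. They are locally bounded because $|v|$ is subharmonic, so their gradients are locally bounded by $C/|x_n|$. A sequence of them converges off $K$, together with the gradients, to a function $v_0\not\equiv0$. By Almgren's formula $v_0$ is homogeneous of degree $\kappa$, and it still satisfies \eqref{even}.

Let $\phi=\partial_jv_0$ with $j<n$. It is locally bounded and homogeneous of degree $\kappa-1<1$, so it vanishes if $\kappa<1$. If $\kappa\ge1$, subharmonicity shows that each nonzero $\phi_\pm$ has Rayleigh quotient on $\partial B_1$ at most $(\kappa-1)(\kappa+n-3)<n-1$. If both were nonzero, a combination with mean zero would violate the Poincar\'e inequality on the sphere. So $\phi$ does not change sign. Being even and harmonic off $K$, it vanishes by the strong maximum principle and Lemma \ref{fields}. Thus $v_0=a|x_n|^\kappa$ with $a\ne0$. But then $x\cdot Dv_0-2v_0=(\kappa-2)v_0$ has a strict sign off $K$, which again contradicts Lemma \ref{fields}.

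So $\kappa=2$, and $v$ is homogeneous of degree two. The measure $\mu=-\Delta v\ge0$ is supported on $K$. Let $R=|x'|^2-(n-1)x_n^2$, and let $\chi$ be a radial cutoff function. By homogeneity,
$$\int\chi|x'|^2\,d\mu=-\int v\,\Delta(\chi R)=0.$$
So $v$ is harmonic off the origin, and hence is a harmonic polynomial.
\end{proof}

\begin{lemma}\label{poisson}
Let $G_k$ have fixed ellipticity constants, with $G_k(0)=0$ and $G_k\to\tr$ locally uniformly. Let $W_k\in C(B_R)$ be uniformly bounded below, satisfy $G_k(D^2W_k)\le0$, and converge locally uniformly in $B_R\setminus K$. Then $W=W_*$ is superharmonic. For $\rho<R$, the solutions of $G_k(D^2H_k)=0$ in $B_\rho$ with boundary values $W_k$ converge locally uniformly to the Poisson integral of $W|_{\partial B_\rho}$.
\end{lemma}

\begin{proof}
By stability $W$ is superharmonic. So it is determined by its values off $K$, and does not change on passing to subsequences. We have $-C\le H_k\le W_k$, so by Harnack's inequality $H_k$ is locally bounded and equicontinuous. Any limit $H$ is a harmonic minorant of $W$ in $B_\rho$, hence lies below the Poisson integral. Conversely, let $\psi$ be a harmonic polynomial with $\psi<W$ on $\partial B_\rho$. Then $\psi<W_k$ there for large $k$, and $H_k\ge\psi-o(1)$ by comparison. As $W$ is lower semicontinuous, $H$ lies above the Poisson integral.
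\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the continuous function
$$\mathcal E(r)=\min_{y\in K^\perp}\|u_r-q_0(\cdot-y)\|_1.$$
Since $u(0)=0$, the optimal $y$ satisfies $q_0(y)\le\mathcal E(r)$. So it suffices to prove $\mathcal E(r)\to0$.

Suppose not, and let $\delta_k=1/k$ with $k$ large. Choose $t_k<k^{-2}$ with $\|u_{t_k}-q_0\|_k\le\delta_k/k$. Let $s_k$ be the largest $r<t_k$ with $\mathcal E(r)=\delta_k$. Then $\mathcal E\le\delta_k$ on $[s_k,kt_k]$. Use the notation \eqref{defs} with $r_0=t_k$ and $\theta=\min\{\theta_0,\frac14\}$, suppressing the dependence on $k$. Let $J$ be the last index with $r_J\ge s_k$, and put
$$X_i=(A_i-A)/\delta_k.$$
By \eqref{basic}, $X_1\to0$ as $k\to\infty$.

\emph{Step 1.} Take any indices $i=i(k)\in[0,J]$, and rescale so that $r_i=1$. For $1\le R\le k$ there is $y^R\in K^\perp$ with $\|u-q_0(\cdot-y^R)\|_R\le\delta_kR^2$. The function $q_0(\cdot-y^{2R})-q_0(\cdot-y^R)$ is affine, and bounded by $5\delta_kR^2$ on $B_R$. Summing over dyadic $R$ we get $\|u-q_0(\cdot-y^1)\|_R\le C\delta_kR^2$ for $1\le R\le k/2$.

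So Lemmas \ref{linear} and \ref{liouville} apply with $y_k=y^1$. The term $b\cdot x$ is removed by replacing $y_k$ with $y_k-\delta_k(A|_{K^\perp})^{-1}b$. Thus, along a subsequence, $w_k$ converges off $K$ to a harmonic homogeneous quadratic polynomial $Q$. By Lemma \ref{poisson} and \eqref{EK}, $w_*=Q$, and for each fixed $l\ge0$,
\begin{equation}\label{first}
X_{i+l}\to D^2Q,\qquad d_{i+l}+e_{i+l}=o(\delta_k).
\end{equation}
Since $w_k\le0$ on the rescaled sets $\Lambda$, their limit $Z$ satisfies
\begin{equation}\label{where}
Z\subset K\cap\{Q\le0\}.
\end{equation}

\emph{Step 2.} Fix $\tau>0$ and a trace-free symmetric matrix $Y$ that equals the identity on $K$. We claim that there is $c_\tau>0$ such that, as $k\to\infty$ and uniformly for $0\le i\le J$,
\begin{equation}\label{drift}
\Big\langle A_{i+2}-A_{i+1},\ \frac{X_{i+1}+X_{i+2}}2-\tau Y\Big\rangle+c_\tau(2d_{i+1}-d_{i+2})\le o(1)(d_i+e_i).
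\end{equation}
It is enough to prove this along a subsequence of any given sequence $i(k)$, so we may use Step 1. Let $\gamma_k=d_i+e_i$. If $\gamma_k=0$, then $u=P_i$ in $B_{1/2}$ by \eqref{below} and the strong minimum principle, and both sides vanish.

Otherwise let $W_k=(u-P_i)/\gamma_k$. By \eqref{below}, $W_k\ge-1$ in $B_{1/2}$ and $\min_{\partial B_\theta}W_k\le1$. The operators $\gamma_k^{-1}(F(A_i+\gamma_kM)-1)$ converge to the trace, because $F$ is $C^1$ near $A$. By the weak Harnack and Harnack inequalities, a subsequence of $W_k$ converges locally uniformly in $B_{1/2}\setminus Z$ to a harmonic function. So Lemma \ref{poisson} applies, and $\mu=-\Delta W\ge0$ is supported on $Z$. For $l\ge1$, the function $(h_{i+l}-P_i)/\gamma_k$ converges to the Poisson integral of $W|_{\partial B_{\theta^l}}$. By \eqref{EK} the convergence is in $C^2$ near $0$.

The polynomial $R=Q-\frac\tau2x\cdot Yx$ is harmonic, and $R\le-\frac\tau2|x|^2$ on $Z$ by \eqref{where}. Green's formula gives
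$$\frac d{d\rho}\Big(\rho^{1-n}\!\int_{\partial B_\rho}\!W\Big)=-\rho^{1-n}\mu(B_\rho),\qquad
\frac d{d\rho}\Big(\rho^{-n-3}\!\int_{\partial B_\rho}\!WR\Big)=-\rho^{-n-3}\!\int_{B_\rho}\!R\,d\mu.$$
Up to positive dimensional factors, the two quantities being differentiated are $H(0)$ and $\langle D^2H(0),D^2R\rangle$, where $H$ is the Poisson integral of $W|_{\partial B_\rho}$. So the first term of \eqref{drift}, divided by $\gamma_k$, converges to
$$c_n\int_{\theta^2}^\theta\rho^{-n-3}\int_{B_\rho}R\,d\mu\,d\rho\ \le\ -\frac{c_n\tau}2\int_{\theta^2}^\theta\rho^{-n-3}\int_{B_\rho}|x|^2\,d\mu\,d\rho.$$
Likewise $(2d_{i+1}-d_{i+2})/\gamma_k$ converges to
$$c_n'\theta^{-2}\int_{\theta^2}^\theta\rho^{1-n}\big(2\mu(B_\rho)-\theta^{-n}\mu(B_{\theta\rho})\big)\,d\rho.$$
The expression in parentheses is at most $2\mu(B_\rho\setminus B_{\theta\rho})\le2(\theta\rho)^{-2}\int_{B_\rho}|x|^2d\mu$. This proves \eqref{drift}, with $c_\tau$ depending only on $n,\theta,\tau$.

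\emph{Step 3.} The first term of \eqref{drift} equals $\frac{\delta_k}2\big(|X_{i+2}-\tau Y|^2-|X_{i+1}-\tau Y|^2\big)$, in the Hilbert--Schmidt norm. Summing over $0\le i\le J$,
$$\frac{\delta_k}2\big(|X_{J+2}-\tau Y|^2-|X_1-\tau Y|^2\big)+c_\tau\sum_{i=1}^{J+1}d_i\le c_\tau d_{J+2}+o(1)\sum_{i=0}^J(d_i+e_i).$$
By Lemma \ref{replace}, $\sum_0^Je_i\le2e_0+C\sum_0^Jd_i$. So the terms $d_1,\dots,d_J$ on the right can be absorbed on the left. What remains on the right is at most $C(d_0+e_0+d_{J+2})$, which is $o(\delta_k)$ by \eqref{first}. As $X_1\to0$, we obtain $\limsup|X_{J+2}|\le2\tau|Y|$. Since $\tau$ is arbitrary, $X_{J+2}\to0$.

Now apply Step 1 with $i=J$. By \eqref{first}, $Q=0$. Since $|w_k|$ is a Pucci subsolution, \eqref{lmp} gives $w_k\to0$ uniformly in $B_1$. Hence $\mathcal E(s_k)\le\theta^{-2}\delta_k\|w_k\|_1=o(\delta_k)$, which contradicts the choice of $s_k$.
\end{proof}

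\section{Proof of Theorem \ref{half}}

When $u\ge0$, the second blowup at a point of $\Sigma_{n-1}$ solves the thin obstacle problem \cite{FSe}. Here it has no sign on the hyperplane, which is the difficulty identified in \cite{JS}. We use instead the sign of its normal derivative, together with the following theorem on spectral partitions:
\begin{quote}
\emph{Among any three disjoint open subsets of $\partial B_1\subset\R^n$, at least one has first Dirichlet eigenvalue at least $\frac32(\frac32+n-2)$.}
\end{quote}
This is elementary for $n=2$. It is due to Helffer, Hoffmann-Ostenhof and Terracini \cite{HHT} for $n=3$, and to Soave and Terracini \cite{ST} for all $n$.

\begin{proof}[Proof of Theorem \ref{half}]
After a translation, rotation and rescaling, let $x^0=0$ and $q_0=\frac12x_n^2$. Assume $v=u-q_0\not\equiv0$, and set
$$H(r)=r^{1-n}\int_{\partial B_r}v^2,\qquad \Phi(r)=\frac{r^{2-n}}{H(r)}\int_{B_r}|Dv|^2,\qquad \Psi(r)=\frac{r^{2-n}}{H(r)}\int_{B_r}v\Delta v.$$
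We have $v\Delta v=q_0\chi_\Lambda\ge0$ and $(x\cdot Dv-2v)\Delta v=0$. As observed in \cite[Lemma 1]{JS}, the frequency formula of \cite[Section 2]{FSe} therefore remains valid:
$$\Phi\ge2,\qquad \Psi\ge0,\qquad r\Phi'\ge2\Psi^2,\qquad rH'/H=2(\Phi+\Psi).$$
Let $\lambda=\Phi(0+)$. Then $r^{-2\lambda}H(r)$ is nondecreasing, and $H(Rr)/H(r)\to R^{2\lambda}$ as $r\to0$ for every $R>0$. As $|v|$ is subharmonic, the estimate in the theorem follows once we show $\lambda\ge\frac52$. Theorem \ref{rate} gives $\lambda>2$. Suppose that $2<\lambda<\frac52$.

Lemma \ref{linear} applies to $w_k=v(\rho_k\cdot)/H(\rho_k)^{1/2}$, with $\rho_k\to0$. The limit satisfies $R^{1-n}\int_{\partial B_R}w^2=R^{2\lambda}$ for all $R$, so it is homogeneous of degree $\lambda$ by Almgren's formula. Its odd part is harmonic, and vanishes because $\lambda$ is not an integer.

Let $g$ be the even function that equals $\partial_nw$ in $\{x_n>0\}$. Then $g\in H^1_{loc}$ is homogeneous of degree $\kappa=\lambda-1\in(1,\frac32)$. Its trace on $K$ is nonpositive because $w$ is superharmonic, and is not identically zero because $w$ is not harmonic. Put $\nu=\kappa(\kappa+n-2)$, $S=\partial B_1$ and $S^+=S\cap\{x_n>0\}$. Then $-\Delta_Sg=\nu g$ in $S^+$. Testing with $x_n$ gives
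$$(\nu-n+1)\int_{S^+}gx_n=-\int_{\partial S^+}g>0.$$
So both $g_+$ and $g_-$ are nonzero. Since $g_+$ has zero trace, we may also test with $g_+$, and we get
\begin{equation}\label{gplus}
\int_S|D_Sg_+|^2=\nu\int_Sg_+^2.
\end{equation}

Next consider the even function $f=g^2-|D'w|^2\in W^{1,1}_{loc}$. For $x_n>0$,
$$\Delta f=2|Dg|^2-2|DD'w|^2,\qquad \partial_nf=-2\operatorname{div}'(g\,D'w).$$
By \eqref{compl}, $g\,D'w$ has zero trace on $K$. So $\partial_nf(\cdot,t)\to0$ in distributions as $t\to0+$, and the formula for $\Delta f$ holds in distributions in all of $\R^n$. By Lemma \ref{fields}, $|D'w|^2$ is subharmonic, so $\Delta|D'w|^2\ge2|DD'w|^2$ as measures. Adding, we get $\Delta(g^2)\ge2|Dg|^2$ in $\R^n$. Testing with a radial function and using homogeneity gives $\int_S|D_Sg|^2\le\nu\int_Sg^2$. By \eqref{gplus},
\begin{equation}\label{gminus}
\int_S|D_Sg_-|^2\le\nu\int_Sg_-^2.
\end{equation}

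Let $\nu'=\frac32(\frac32+n-2)>\nu$. The restriction of $g_+$ to the open set $U=S^+\cap\{g>0\}$ belongs to $H^1_0(U)$. By \eqref{gplus}, some open set $U_1\Subset U$ has first eigenvalue less than $\nu'$. Let $U_2$ be its reflection in $K$, and let $U_3=S\setminus(\overline U_1\cup\overline U_2)$. Then $g_-\in H_0^1(U_3)$, so by \eqref{gminus} the first eigenvalue of $U_3$ is also less than $\nu'$. This contradicts the partition theorem. Hence $\lambda\ge\frac52$.

The $C^{1,1/2}$ hypersurface is obtained from Whitney's theorem as before. For optimality, there are planar solutions with a cusp at which $q_0=\frac12x_2^2$ and $u-q_0$ has exact order $|x|^{5/2}$; see \cite{KN} and \cite[Section 3]{JS}. Adding dummy variables gives examples for every $n$.
\end{proof}

\section{Proof of Theorem \ref{counter}}

We start from a homogeneous solution that is not a polynomial, and let its amplitude and orientation vary slowly with $\log|x|$. To find one operator that works at all scales, we need differences of the Hessians in this two-parameter family to be uniformly indefinite, and to control the differences of the parameters.

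Identify $\R^{24}$ with triples of octonions, and let
$$P(x)=\operatorname{Re}\big((x_1x_2)x_3\big),\qquad w_0(x)=P(x)/|x|.$$
The matrix $D^2P(x)$ has zero diagonal $8\times8$ blocks. For $\{i,j,l\}=\{1,2,3\}$, its $(i,j)$ block $L_{ij}(x_l)$ is linear in $x_l$, and is $|x_l|$ times an orthogonal matrix. We use the following fact \cite[Corollary 3.2]{NV}. For $|x|=1$, let $T_1\ge T_2\ge T_3$ be the roots of $T^3-T+2P(x)$. Then the eigenvalues of $D^2P(x)$, in decreasing order, satisfy
$$\lambda_2=\dots=\lambda_7=T_1,\qquad\lambda_{10}=\dots=\lambda_{15}=T_2,\qquad\lambda_{18}=\dots=\lambda_{23}=T_3.$$
As quadratic forms on $x^\perp$ we have $D^2w_0(x)=D^2P(x)-P(x)I$. By interlacing, the eigenvalues $\lambda_4,\lambda_{12},\lambda_{20}$ of $D^2w_0(x)$ are $T_j-P(x)$, $j=1,2,3$.

Let $S_1$ be a skew-symmetric $8\times8$ matrix with singular values $1$ and $0$, each of multiplicity four. Let $S_2=S_1/4$, $S_3=0$ and $O_s=\operatorname{diag}(e^{sS_1},e^{sS_2},e^{sS_3})$. For $0<\kappa\le1$, $0\le s\le s_0$ and $|y|=1$, put
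$$\mathcal H(\kappa,s,y)=\kappa\,D^2(w_0\circ O_s)(y).$$

\begin{lemma}\label{hyper}
If $s_0$ is small, there is $c>0$ such that every difference $M=\mathcal H(\kappa,s,y)-\mathcal H(\tilde\kappa,\tilde s,\tilde y)$ satisfies
$$\Xi:=\min\{\lmax(M),-\lmin(M)\}\ge c\,\mathcal D,\qquad \mathcal D:=|\kappa-\tilde\kappa|+\kappa|s-\tilde s|+\kappa|y-\tilde y|.$$
\end{lemma}

\begin{proof}
Let $f=\kappa P(O_sy)$, and let $t=\kappa(T_1,T_2,T_3)$, with the roots taken at $O_sy$. Define $\tilde f$ and $\tilde t$ likewise. We first show, in the spirit of \cite[Lemma 4.1]{NV}, that
\begin{equation}\label{ff}
|f-\tilde f|\le5\,\Xi.
\end{equation}
We have $\sum t_j=0$, $|t|^2=2\kappa^2$ and $f=-\sum t_j^3/(3|t|^2)$. Differentiate the last expression along the plane $\sum t_j=0$, using $2f/\kappa=T_j-T_j^3$. This gives $df=\sum p_j\,dt_j$, where
$$p_j=\frac23-\frac{t_j^2+2ft_j}{|t|^2}=\frac16+\frac12(1-T_j^2)^2\ge\frac16,\qquad\sum p_j=1.$$
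Put $\nu_j=(t_j-f)-(\tilde t_j-\tilde f)$. Integrating along the segment from $\tilde t$ to $t$, we get $\sum\bar p_j\nu_j=0$ with $\bar p_j\ge\frac16$ and $\sum\bar p_j=1$. Each $\nu_j$ is a difference of eigenvalues with the same index, so $\lmin(M)\le\nu_j\le\lmax(M)$ by Weyl's inequality. Hence $|\nu_j|\le5\,\Xi$. Since $\sum\nu_j=-3(f-\tilde f)$, we get \eqref{ff}.

Let $\xi=\kappa O_sy$, $\tilde\xi=\tilde\kappa O_{\tilde s}\tilde y$, and
$$N=O_s^TD^2P(\xi)O_s-O_{\tilde s}^TD^2P(\tilde\xi)O_{\tilde s}.$$
On $\{y,\tilde y\}^\perp$ the quadratic forms $M$ and $N-(f-\tilde f)I$ agree. For $i<j$, let $\sigma$ be the third largest singular value of the block $N_{ij}$. As $N$ has zero diagonal blocks, $N\ge\sigma I$ on one three-dimensional subspace and $N\le-\sigma I$ on another. Both meet $\{y,\tilde y\}^\perp$ nontrivially, so $\sigma\le6\,\Xi$ by \eqref{ff}.

With $\tau=s-\tilde s$ and $L=L_{ij}$, the block $N_{ij}$ has the same singular values as
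$$e^{-\tau S_i}L(\xi_l)e^{\tau S_j}-L(\tilde\xi_l)=L(\xi_l-\tilde\xi_l)-\tau S_iL(\xi_l)+\mathcal R.$$
Put $a=|\tau|\,\|S_i\|\,|\xi_l|$ and $b=|\xi_l-\tilde\xi_l|$, where $\|\cdot\|$ is the operator norm. Since $\|S_j\|\le\|S_i\|/4$, we have $\|\mathcal R\|\le a/3$ if $s_0$ is small. Test on the kernel of $S_iL(\xi_l)$ and on its orthogonal complement, which are both four-dimensional when $\xi_l\neq0$. This gives
$$\sigma\ge\max\{b-\tfrac a3,\ \tfrac{2a}3-b\}\ge\tfrac19(a+b),$$
which is also clear when $\xi_l=0$. Summing over the three blocks, $|\xi-\tilde\xi|+\kappa|s-\tilde s|\le C\,\Xi$. This implies the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $n=24$ first. On the unit square let $V(\kappa,z)=\kappa(1-\kappa)z(1-z)$, and consider the system
$$(\dot\kappa,\dot z)=(\partial_zV,-\partial_\kappa V)-V\,DV.$$
The four corners are hyperbolic saddles, and the sides form a heteroclinic cycle. Fix an orbit in the open square other than the center. Along it $\dot V=-V|DV|^2<0$, so its $\omega$-limit set lies in the boundary, and contains a corner. The orbit is not on the stable manifold of any corner. So with each corner the $\omega$-limit set contains the outgoing side, and hence the next corner. Therefore
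$$\liminf_{t\to\infty}\kappa(t)=0,\qquad\limsup_{t\to\infty}\kappa(t)=1.$$

Put $s=s_0z$. For small $\delta>0$ and $0<|x|<1$, define
$$w(x)=\kappa(t)\,w_0(O_{s(t)}x),\qquad t=-\delta\log|x|.$$
The polynomial giving $\dot\kappa$ is divisible by $\kappa$. Hence, with $y=x/|x|$,
$$D^2w(x)=\mathcal H(\kappa,s,y)+\delta\kappa\,\mathcal G_\delta(\kappa,s,y),$$
where $\mathcal G_\delta$ is bounded in $C^1$ uniformly for $\delta\le1$. Between two points, $\mathcal H$ and $\kappa\mathcal G_\delta$ change by at most $C\mathcal D$. Fix $\delta$ small. By Lemma \ref{hyper}, every difference $M=D^2w(x)-D^2w(\tilde x)$ satisfies $\lmax(M)\ge c|M|$. So $\M^+(M)\ge0$ for a suitable choice of ellipticity constants.

Let $u=\frac12|x|^2+\eps w$ and $u(0)=0$, with $\eps>0$ so small that $D^2u\ge\frac12I$. Then $u\in C^{1,1}(B_1)$ is convex and $\Lambda=\{0\}$. The operator
$$G(M)=\inf_{0<|x|<1}\M^+\big(M-D^2u(x)\big)$$
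is uniformly elliptic, $G(D^2u)=0$ in $B_1\setminus\{0\}$, and $G(0)<0$. So $u$ solves \eqref{P} with $F=1+G/|G(0)|$.

Take $t_j\to\infty$ with $\kappa(t_j)\to0$, and put $r_j=e^{-t_j/\delta}$. Since $|\dot\kappa|\le C\kappa$, we have $u_{r_j}\to\frac12|x|^2$ locally uniformly, and in $C^2_{loc}(\R^n\setminus\{0\})$. So $F(I)=1$ and $0\in\Sigma$. On the other hand,
$$\max_{\partial B_1}\big(u_r-\tfrac12|x|^2\big)=\eps\,\kappa(-\delta\log r)\max_{\partial B_1}P$$
does not tend to $0$. Thus $u_r$ has no limit.

For $n>24$, add $\frac12\sum_{j>24}x_j^2$ to $u$. Apply $G$ to the upper left $24\times24$ block of $M$, add $\sum_{j>24}(M_{jj}-1)$ to it, and define $F$ as before.
\end{proof}

\end{document}
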